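\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}

\title[Uniqueness of the Bryant soliton]{Uniqueness of the Bryant soliton without curvature positivity, and four-dimensional gradient Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete steady gradient Ricci soliton of dimension $n\ge4$ which is asymptotic to the round cylinder is the Bryant soliton. This removes the hypothesis of positive sectional curvature from a theorem of Brendle. The proof shows that any other such soliton would be conformal to an asymptotically flat, scalar-flat manifold of negative mass. In dimension four, it follows that $\RR^4$ and the Bryant soliton are the only steady solitons with entropy larger than that of $\Sp^2\times\RR^2$. It also follows that shrinking solitons in the same entropy range satisfy a uniform estimate $|Rm|\le A+\varepsilon f$ away from regions modeled on the Bryant soliton.
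\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a complete connected Riemannian manifold and let $f$ be a smooth function on it. The triple $(M,g,f)$ is a \emph{gradient shrinking Ricci soliton} if $Ric+Hess\,f=\frac12g$. It is a \emph{gradient steady Ricci soliton} if
\begin{equation}\label{steady}
Ric=Hess\,f .
\end{equation}
The sign in \eqref{steady} is chosen so that $f$ grows at infinity in the cases of interest. Both classes model singularities of the Ricci flow. In dimension three such models have nonnegative curvature \cite{Chen}. From dimension four on no sign is available, so applications require classification theorems that do not assume one.

The two classes are closely linked. A shrinking soliton, normalized by $R+|\nabla f|^2=f$, satisfies $0\le R\le f$. In dimension four, Munteanu and Wang \cite{MW15} bounded the curvature tensor when $R$ is bounded. Cao, Ribeiro and Zhou \cite{CRZ} extended their estimates to the case $R\le A+\varepsilon f$. What lies outside this hypothesis is the regime where the curvature is comparable to $f$. There, as Chow, Freedman, Shin and Zhang \cite{CFSZ} observed, rescaling produces a steady soliton.

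The basic steady soliton is the rotationally symmetric one on $\RR^n$ found by Bryant \cite{Bry}. We call a noncompact steady soliton \emph{asymptotically cylindrical with group $\Gamma$} if $R>0$ outside a compact set and, for every divergent sequence $x_i$,
\[
(M,\,R(x_i)g,\,x_i)\longrightarrow(\Sp^{n-1}/\Gamma)\times\RR
\]
in the pointed smooth sense. Here $\Sp^{n-1}/\Gamma$ is a fixed spherical space form, scaled to have scalar curvature one. No rate of convergence is required.

Brendle \cite{Br13} proved Perelman's assertion that the Bryant soliton is the only nonflat noncollapsed steady soliton in dimension three. In higher dimensions, he showed \cite{Br14} that an asymptotically cylindrical steady soliton with trivial group and \emph{positive sectional curvature} is the Bryant soliton. Later uniqueness theorems replace positivity by some other global condition. These include nonnegative curvature operator with linear decay (Deng and Zhu \cite{DZ}), a pinching condition (Zhao and Zhu \cite{ZZ}), a quantitative rigidity condition (Law \cite{Law}) and, in dimension four, half-harmonic Weyl curvature (Cao and Xie \cite{CX}). See also \cite{CC} for the locally conformally flat case and \cite{Fang} for recent work in dimension four. On the other hand, Bamler, Chow, Deng, Ma and Zhang \cite{BCDMZ} showed that a four-dimensional steady singularity model with tangent flow $\Sp^3\times\RR$ at infinity is asymptotically cylindrical. This controls the curvature only outside a compact set.

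Our main result is that the asymptotic condition suffices.

\begin{theorem}\label{thmA}
Let $(M^n,g,f)$, $n\ge4$, be a complete gradient steady Ricci soliton which is asymptotically cylindrical with trivial group. Then, up to scaling, $(M,g)$ is isometric to the Bryant soliton.
\end{theorem}

Nothing is assumed about the curvature or topology of the compact part of $M$. We deduce Theorem \ref{thmA} from the positive mass theorem and the following statement, which holds for every group.

\begin{theorem}\label{thmB}
Let $(M^n,g,f)$, $n\ge4$, be a complete gradient steady Ricci soliton which is asymptotically cylindrical with group $\Gamma$. Then either
\begin{enumerate}
\item[(i)] $\Gamma$ is trivial and $(M,g)$ is the Bryant soliton up to scaling, or
\item[(ii)] $g$ is conformal to a complete scalar-flat metric which is asymptotic to $\RR^n/\Gamma$ and has negative ADM mass.
\end{enumerate}
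\end{theorem}

\begin{remark}
Case (ii) occurs. Appleton \cite{App} constructed asymptotically cylindrical steady solitons on the line bundles $\mathcal O(-k)\to\mathbb{CP}^1$ for $k\ge3$. This is the same range in which LeBrun's scalar-flat metrics \cite{LeB} have negative mass. Conversely, every positive mass theorem for asymptotically locally Euclidean (ALE) manifolds now gives a nonexistence theorem for solitons. For instance, both spin structures on $\RR^4/\{\pm1\}$ admit parallel spinors, so the mass of a spin manifold with this end and $R\ge0$ is nonnegative \cite{Dahl}. Hence no four-dimensional spin steady soliton is asymptotic to $\mathbb{RP}^3\times\RR$.
\end{remark}

In dimension four, the asymptotic condition can be replaced by a bound on Perelman's entropy $\nu(g)$. For a shrinking soliton, $e^{\nu(g)}$ equals the Gaussian density $\Theta=(4\pi)^{-n/2}\int_Me^{-f}dV$ \cite{LW}. The densities of $\Sp^3\times\RR$ and $\Sp^2\times\RR^2$ are $2\sqrt\pi e^{-3/2}\approx0.791$ and $2/e\approx0.736$ \cite{CHI}.

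\begin{theorem}\label{thmC}
Let $(M^4,g,f)$ be a complete gradient steady Ricci soliton with $\nu(g)>\log(2/e)$. Then $(M,g)$ is either flat $\RR^4$ or, up to scaling, the Bryant soliton.
\end{theorem}

\begin{remark}
The constant is sharp. By \cite{CMZ}, the product of the three-dimensional Bryant soliton with a line has $\nu=\log(2/e)$, while the four-dimensional Bryant soliton has $\nu=\log\Theta(\Sp^3\times\RR)$. We do not treat solitons at or below the threshold.
\end{remark}

Finally, we return to shrinking solitons. The next result describes, in the same entropy range, the regime left out in \cite{CRZ}. Two pointed manifolds are \emph{$\eta$-close} if their balls of radius $1/\eta$ are $\eta$-close in $C^{[1/\eta]}$.

\begin{theorem}\label{thmD}
Given $\theta>2/e$ and $\varepsilon,\eta>0$, there is a constant $A$ with the following property. Let $(M^4,g,f)$ be a complete gradient shrinking Ricci soliton with $\Theta\ge\theta$, and let $x\in M$. Then either
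\begin{enumerate}
\item[(i)] $|Rm|(x)\le A+\varepsilon f(x)$, or
\item[(ii)] $(M,f(x)g,x)$ is $\eta$-close to the Bryant soliton, based at one of its points.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not construct Killing fields, as is done in \cite{Br13,Br14}. Instead, we compare $R$ with the scalar curvature of the Bryant soliton, regarded as a function of the potential, and then make a conformal change. This scheme comes from the uniqueness theory of static stars \cite{BS,LM}. The comparison function was used by Brendle in \cite{Br11}, and our comparison argument follows the pattern of the eigenfunction estimates in \cite{Kr,BQ}. The scheme applies here because the soliton turns out to be exponentially close to the Bryant soliton at infinity. This forces the mass of the conformal metric to vanish.
\end{remark}

Section \ref{back} collects identities, first asymptotic estimates and the results we quote. Theorems \ref{thmA} and \ref{thmB} are proved in Section \ref{main}, and Theorems \ref{thmC} and \ref{thmD} in Section \ref{four}.

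\section{Background}\label{back}

Throughout, $d=n-1\ge3$. On a steady soliton we write $X=\nabla f$ and $\cL=\Delta+\nabla_X$. The function $R+|X|^2$ is constant. When it is positive, we scale the metric so that
\begin{equation}\label{norm}
R+|X|^2=1 .
\end{equation}
Let $Q$ be the quadratic term in Hamilton's evolution equation $\partial_tRm=\Delta Rm+Q(Rm)$. The following identities are standard.

\begin{lemma}\label{ident}
On a steady soliton satisfying \eqref{norm} we have:
\begin{enumerate}
\item $\Delta f=R$, $\ \cL f=1$, $\ \nabla X=Ric$ and $\cL X=0$.
\item $\nabla R=-2Ric(X)$ and $\cL R=-2|Ric|^2$.
\item $\cL Rm=-Q(Rm)$.
\item $R_{ijkl}X_l=\pm(\nabla_iR_{jk}-\nabla_jR_{ik})$, the sign depending on conventions.
\end{enumerate}
\end{lemma}

We will use two global results. The first is due to Munteanu and Wang \cite{MW11}.

\begin{proposition}\label{ends}
A complete steady soliton which is not Ricci-flat has exactly one end.
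\end{proposition}

The second is the positive mass theorem. See \cite{SY79,Sch} for $n\le7$, \cite{Wit} for spin manifolds, and \cite{SY22,Loh} for the general case.

\begin{proposition}\label{pmt}
A complete orientable asymptotically flat manifold with nonnegative, integrable scalar curvature has nonnegative ADM mass.
\end{proposition}

Where $X\ne0$, let $e_0=X/|X|$, and let $\pi=g-e_0\otimes e_0$ be the metric on the level sets $\Sigma_s=\{f=s\}$. With $\odot$ the Kulkarni--Nomizu product, $\Pi=\frac12\pi\odot\pi$ is the curvature tensor of the unit cylinder with axis $e_0$.

\begin{lemma}\label{asym}
Let $(M,g,f)$ be asymptotically cylindrical with group $\Gamma$. Then $R>0$ on $M$, and $f\to+\infty$ at infinity. As $f\to\infty$,
\begin{gather}
fR\to\frac d2,\qquad \langle X,\nabla R\rangle=-\Big(\frac2d+o(1)\Big)R^2,\label{as1}\\
Rm=\frac{R}{d(d-1)}\,\Pi+o(R),\qquad|\nabla^mRm|=o(R^{1+m/2})\quad(m\ge1).\label{as2}
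\end{gather}
Moreover, as $s\to\infty$, the level set $\Sigma_s$ with the metric $\frac1{2(d-1)s}g$ converges smoothly to the quotient $\Sp^d/\Gamma$ of the unit sphere.
\end{lemma}

\begin{proof}
Since $\cL R\le0$ and $R>0$ outside a compact set, the minimum principle gives $R>0$ on $M$. Convergence to the cylinder gives the derivative bounds in \eqref{as2} and $|Ric|^2=(\frac1d+o(1))R^2$. Hence
\[
\langle X,\nabla R\rangle=-\Delta R-2|Ric|^2=-\Big(\frac2d+o(1)\Big)R^2 .
\]
The left side is $o(R^{3/2})$, because $|X|\le1$. Therefore $R\to0$ and $|X|\to1$ at infinity.

Choose a compact set $K$ outside of which $|X|^2\ge\frac12$ and $\langle X,\nabla R^{-1}\rangle\ge\frac1d$. As $R^{-1}$ is positive, the integral curve of $-X$ from a point $x$ must reach $K$. This takes time at least $dist(x,K)$, so $f(x)\ge\min_Kf+\frac12dist(x,K)$. Along integral curves of $X$ we have $d(R^{-1})/df\to2/d$, which gives $fR\to d/2$.

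Now let $x_i$ diverge. In the metric $R(x_i)g$, the function $\sqrt{R(x_i)}\,(f-f(x_i))$ has gradient of length tending to one, and its Hessian tends to zero with all derivatives. So it converges to an axial coordinate on the cylinder. This gives the first formula in \eqref{as2}. It also gives the last assertion, since $\Sigma_s$ is connected for large $s$ by Proposition \ref{ends}.
\end{proof}

\begin{example}\label{bryant}
The Bryant soliton is a metric $g_B=dr^2+\varphi^2g_{\Sp^d}$ on $\RR^n$. It has positive sectional curvature and is asymptotically cylindrical \cite{Bry,Br14}. Normalize it by \eqref{norm}, let its potential vanish at the tip, and use the potential $s\in[0,\infty)$ as the radial variable. Write $\rho(s)$ for the scalar curvature. From now on a prime denotes $d/ds$.

We have $\rho(0)=1$, $\rho'<0$ and $dr=(1-\rho)^{-1/2}ds$. By Lemma \ref{ident}(2), the radial and tangential Ricci curvatures are
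\[
\alpha_B=-\frac{\rho'}2,\qquad\beta_B=\frac1d\Big(\rho+\frac{\rho'}2\Big).
\]
The equation $\cL R=-2|Ric|^2$ becomes
\begin{equation}\label{ode}
(1-\rho)\rho''+\rho'+\frac12(\rho')^2+\frac2d\Big(\rho+\frac{\rho'}2\Big)^2=0,
\end{equation}
and the tangential part of \eqref{steady} reads
\begin{equation}\label{phi}
(\log\varphi)'=\frac{\beta_B}{1-\rho}.
\end{equation}
By Lemma \ref{asym}, as $s\to\infty$,
\begin{equation}\label{rhoas}
\rho\sim\frac d{2s},\qquad\rho'\sim-\frac2d\rho^2,\qquad\rho''=o(\rho^2),\qquad\varphi^2\sim2(d-1)s .
\end{equation}

Let $v_B(s)$ be the integral of the exponential of the potential over the region where the potential is less than $s$. Since $div(e^fX)=e^f$, the divergence theorem and the coarea formula give
\begin{equation}\label{vB}
(\log v_B)'=\frac1{1-\rho}.
\end{equation}

The Bryant soliton is conformally flat. Define $\xi$ by $d\xi/\xi=dr/\varphi$, with $\xi/r\to1$ at the tip. Then $(\xi/\varphi)^2g_B=d\xi^2+\xi^2g_{\Sp^d}$, and $\log\xi$ is comparable to $\sqrt s$ for large $s$. Put
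\[
\Phi=(\xi/\varphi)^{\frac{n-2}2},\qquad c_n=\frac{4(n-1)}{n-2},
\]
and regard $\Phi$ as a function of $s$.
\end{example}

The following sign is what makes the conformal change work.

\begin{lemma}\label{sign}
The function $\Lambda=\Phi-c_n\Phi'$ is positive on $(0,\infty)$, and
\begin{equation}\label{Phi}
c_n(1-\rho)\Phi''=\rho\Lambda .
\end{equation}
\end{lemma}

\begin{proof}
On the Bryant soliton, $\Delta\Phi=\rho\Phi'+(1-\rho)\Phi''$. The conformal metric is scalar-flat, so $c_n\Delta\Phi=\rho\Phi$, which is \eqref{Phi}. It follows that $\Lambda'+\frac\rho{1-\rho}\Lambda=\Phi'$. By \eqref{vB}, this means
\[
(e^{-s}v_B\Lambda)'=e^{-s}v_B\Phi'.
\]
Positive curvature gives $d\varphi/dr<1$ for $r>0$. Hence $\frac d{dr}\log(\xi/\varphi)>0$, that is, $\Phi'>0$. Near the tip, $\Phi$ and $s$ are smooth even functions of $r$, and $s\sim r^2/2n$. So $\Lambda$ is bounded there, while $v_B(0)=0$. Integrating from $0$ gives $\Lambda>0$.
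\end{proof}

\section{Proof of Theorems \ref{thmA} and \ref{thmB}}\label{main}

In this section, $(M^n,g,f)$ is asymptotically cylindrical with group $\Gamma$ and satisfies \eqref{norm}. We first show that the end is exponentially close to that of the Bryant soliton. We then compare scalar curvatures on all of $M$, and finally make the conformal change.

A tensor field on the end will be called \emph{negligible} if each of its covariant derivatives, including the field itself, is $O(e^{-\delta f})$ for some $\delta>0$. The rate may depend on the order of the derivative. By interpolation along geodesics, a field is negligible as soon as it decays exponentially and has bounded derivatives of all orders.

A tensor at a point of the end is \emph{isotropic} if it is invariant under the group $O(d)$ of linear isometries that fix $X$. The isotropic curvature tensors are spanned by $g\odot g$ and $g\odot(X\otimes X)$. We decompose orthogonally
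\[
Rm=S+Z,\qquad S=a\,g\odot g+b\,g\odot(X\otimes X),
\]
where $Z$ is perpendicular to all isotropic tensors. By Lemma \ref{asym},
\[
Z=o(R),\qquad a,b=O(R),\qquad\nabla b=O(R^{3/2}).
\]
Note also that $\nabla X=Ric$ is isotropic up to an error $O(|Z|)$.

\begin{proposition}\label{decay}
The tensor $Z$ is negligible.
\end{proposition}

\begin{proof}
Let $\nabla^\top$ denote the gradient along the level sets, and put $\mathcal E=|\nabla Z|+R|Z|$. Differentiating $S$ gives
\begin{equation}\label{dRm}
\nabla Rm=\nabla^\top a\otimes(g\odot g)+\nabla^\top b\otimes\big(g\odot(X\otimes X)\big)+I+O(\mathcal E),
\end{equation}
with $I$ isotropic. Complete $e_0$ to an orthonormal frame $e_0,\dots,e_d$. By reflection, every component of $I$ in which the index $1$ occurs exactly once is zero. Insert \eqref{dRm} in the Bianchi identities
\begin{align*}
\nabla_1R_{2323}+\nabla_2R_{3123}+\nabla_3R_{1223}&=0,\\
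\nabla_1R_{2020}+\nabla_2R_{0120}+\nabla_0R_{1220}&=0 .
\end{align*}
The first one is available because $d\ge3$. We obtain $2\nabla_1a=O(\mathcal E)$ and $2\nabla_1a+|X|^2\nabla_1b=O(\mathcal E)$. Since $e_1$ is an arbitrary unit vector tangent to the level set,
\begin{equation}\label{schur}
|\nabla^\top a|+|\nabla^\top b|\le C\mathcal E .
\end{equation}

Thus $\nabla Rm$ is isotropic up to $O(\mathcal E)$. By Lemma \ref{ident}(4), so is $Rm(\cdot,\cdot,\cdot,X)$, whose nonisotropic part is $Z(\cdot,\cdot,\cdot,X)$. Write $Z=Z^\top+Z^\perp$, where $Z^\top$ consists of the components with no index $0$. We have shown that
\begin{equation}\label{mixed}
|Z^\perp|\le C\mathcal E .
\end{equation}

By Lemma \ref{ident}(3),
\begin{equation}\label{boch}
\tfrac12\cL|Z|^2=|\nabla Z|^2-\langle Q(Rm),Z\rangle-\langle\cL S,Z\rangle .
\end{equation}
We estimate the last two terms. Since $\cL X=0$, we have $\cL(X\otimes X)=2Ric^2$. So, up to isotropic terms,
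\[
\cL S=2\,g\odot\big(b\,Ric^2+Ric(\nabla b)\otimes X+X\otimes Ric(\nabla b)\big).
\]
The component of $Ric(\nabla b)$ orthogonal to $X$ is $O(R|\nabla^\top b|+|\nabla b||Z|)$. Using \eqref{schur}, we get
\begin{equation}\label{LS}
|\langle\cL S,Z\rangle|\le CR\,|\nabla Z||Z|+CR^{3/2}|Z|^2 .
\end{equation}

Next, $Q(S)$ is isotropic, and $S=k\Pi+o(R)$ with $k=R/(d(d-1))$. Therefore
\[
\langle Q(Rm),Z\rangle=\langle DQ_{k\Pi}(Z^\top),Z^\top\rangle+O(R|Z^\perp||Z|)+o(R)|Z|^2 .
\]
The first term on the right is computed in the $d$-dimensional space $e_0^\perp$. There, $k\Pi$ has constant curvature $k$, and $Z^\top$ has zero scalar curvature. The linearization of $Q$ at constant curvature $k$ annihilates Weyl tensors and multiplies the traceless Ricci part by $2(d-2)k$; see \cite{Hui} or \cite[Lemma 2.1]{BW}. By \eqref{as1} and \eqref{mixed},
\begin{equation}\label{QZ}
\langle Q(Rm),Z\rangle\le\Big(\frac{d-2}{d-1}+o(1)\Big)\frac{|Z|^2}f+CR\,|\nabla Z||Z| .
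\end{equation}

The terms $CR|\nabla Z||Z|$ in \eqref{LS} and \eqref{QZ} are absorbed by $|\nabla Z|^2$ in \eqref{boch}, at the cost of $O(R^2)|Z|^2$. Fix $\gamma$ with $\frac{d-2}{d-1}<\gamma<1$. For $s_0$ large, we conclude that
\[
\cL|Z|^2+\frac{2\gamma}f|Z|^2\ge0\qquad\text{on }\{f\ge s_0\}.
\]

On the other hand,
\[
\cL f^{-2}=-2f^{-3}+6|X|^2f^{-4},\qquad\cL e^{-f/2}\le-\tfrac14e^{-f/2}.
\]
After increasing $s_0$, both $f^{-2}$ and $e^{-f/2}$ are strict supersolutions of $\cL+2\gamma/f$ on $\{f\ge s_0\}$. Choose $C_0$ with $|Z|^2\le C_0e^{-f/2}$ on $\Sigma_{s_0}$. For $\epsilon>0$, the quotient
\[
\frac{|Z|^2}{C_0e^{-f/2}+\epsilon f^{-2}}
\]
tends to zero at infinity, because $Z=o(1/f)$. It has no positive interior maximum, so it is at most one. Letting $\epsilon\to0$ gives $|Z|^2\le C_0e^{-f/2}$. All derivatives of $Z$ are bounded, so $Z$ is negligible.
\end{proof}

\begin{proposition}\label{profile}
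After adding a constant to $f$, the function $R-\rho(f)$ is negligible. Moreover, in the coordinates given by the flow of $X/|X|^2$, the end of $M$ is $[s_0,\infty)\times\Sp^d/\Gamma$ and
\begin{equation}\label{endmetric}
g=\frac{ds^2}{1-R}+\varphi(s)^2h_s .
\end{equation}
Here $h_s$ converges to a metric $h$ of constant curvature one, and all derivatives of $h_s-h$ decay exponentially in $s$.
\end{proposition}

\begin{proof}
Let $\alpha=Ric(e_0,e_0)$. By Proposition \ref{decay} and Lemma \ref{ident}(2), the following relations hold up to negligible errors:
\begin{equation}\label{ricsym}
Ric=\alpha\,e_0\otimes e_0+\frac{R-\alpha}d\,\pi,\qquad\nabla R=-2\alpha X .
\end{equation}
Let $\sigma(s)$ be an integral curve of $X/|X|^2$ with $f(\sigma(s))=s$, and put $q(s)=R(\sigma(s))$. Then $q'=-2\alpha$ along $\sigma$. By \eqref{ricsym}, $\cL R$ equals $-2\alpha-2\langle\nabla\alpha,X\rangle$ up to a negligible error, and along $\sigma$ this expression is $q'+(1-q)q''$. Hence $q$ solves \eqref{ode} up to an error $O(e^{-\delta s})$. Also, $q$ and $q'$ tend to zero.

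Write \eqref{ode} as $\rho''=\mathcal F(\rho,\rho')$, and note that $\partial_2\mathcal F(0,0)=-1$. Define $\Psi$ on $(0,1)$ by $\rho'=\Psi(\rho)$. Then $\mathcal F(t,\Psi(t))=\Psi(t)\,d\Psi/dt$. By \eqref{rhoas}, $\Psi(t)\sim-\frac2dt^2$ and $d\Psi/dt\to0$ as $t\to0$. So $y=q'-\Psi(q)$ satisfies
\[
y'=\mathcal F(q,\Psi(q)+y)-\mathcal F(q,\Psi(q))-\frac{d\Psi}{dt}(q)\,y+O(e^{-\delta s})=(-1+o(1))\,y+O(e^{-\delta s}).
\]
It follows that $y$ decays exponentially. If $\rho^{-1}$ is the inverse function of $\rho$, then
\[
\big(\rho^{-1}(q)\big)'=1+\frac y{\Psi(q)} ,
\]
and $|\Psi(q)|$ is comparable to $s^{-2}$. Thus $\rho^{-1}(q(s))-s$ converges exponentially fast to a constant. We add this constant to $f$. Then $q-\rho$ decays exponentially. Since $\nabla^\top R$ is negligible and $\Sigma_s$ has diameter $O(\sqrt s)$, the function $R-\rho(f)$ decays exponentially. Its derivatives are bounded, so it is negligible.

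By \eqref{ricsym}, the restriction of $Ric-\beta_B(f)g$ to the level sets is now negligible. The induced metrics $g_s$ on $\Sigma_s$ satisfy $\partial_sg_s=2Ric/(1-R)$. Comparing with \eqref{phi}, we find that $h_s=\varphi^{-2}g_s$ has the following property: $\partial_sh_s$ and all its derivatives decay exponentially, when measured with respect to $h_s$. Indeed, passing from $g_s$ to $h_s$ only introduces powers of $\varphi=O(\sqrt s)$. Hence $h_s$ converges smoothly and exponentially fast to a metric $h$. By Lemma \ref{asym} and \eqref{rhoas}, $h$ is the unit round metric on $\Sp^d/\Gamma$.
\end{proof}

We keep this normalization of $f$. The next proposition carries the information at infinity into the compact part of $M$.

\begin{proposition}\label{compare}
Either $\Gamma$ is trivial and $(M,g)$ is the Bryant soliton, or
\[
\min_Mf>0\qquad\text{and}\qquad R\ge\rho(f)\ \text{ on }M .
\]
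\end{proposition}

\begin{proof}
Let $m=\min f$ and $c_0=\max\{0,-m\}$. For $c>c_0$, consider
\[
u_c=R-\rho(f+c),
\]
which is increasing in $c$. By \eqref{rhoas}, $\rho(f)-\rho(f+c)$ is comparable to $f^{-2}$ at infinity. So Proposition \ref{profile} shows that each $u_c$ is positive outside a compact set. Since $R>0$, we have $u_c>0$ on all of $M$ when $c$ is large.

We claim that $u_c>0$ for every $c>c_0$. Otherwise there is a largest $c>c_0$ for which $u=u_c$ has a zero, and then $u\ge0$. At a zero of $u$ we have $R=\rho(f+c)<1$, so $X\ne0$ nearby. Evaluate $\rho$ and its derivatives at $f+c$. Near such a zero,
\[
\alpha=Ric(e_0,e_0)=-\frac{\rho'}2-\frac{\langle\nabla u,X\rangle}{2|X|^2},\qquad R=\rho+u .
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
|Ric|^2\ge\alpha^2+\frac1d(R-\alpha)^2 .
\end{equation}
Therefore
\[
\cL u\le-2\alpha^2-\frac2d(R-\alpha)^2-\rho'-(1-R)\rho'' .
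\]
By \eqref{ode}, the right side vanishes when $u=0$ and $\nabla u=0$. So $\cL u\le C(u+|\nabla u|)$ locally. By the strong maximum principle, the zero set of $u$ is open, and hence $u\equiv0$. This contradicts the positivity of $u$ at infinity, and the claim follows.

Letting $c\to c_0$, we obtain $R\ge\rho(f+c_0)$. If $m>0$, this is the second alternative.

Suppose that $m\le0$, and put $F=f-m$. Then $\min F=0$ and
\begin{equation}\label{grad}
|\nabla F|^2\le1-\rho(F).
\end{equation}
Let $v(s)=\int_{\{F<s\}}e^FdV$. Since $div(e^F\nabla F)=e^F$, for almost every $s>0$ we have
\[
v(s)=e^s\int_{\{F=s\}}|\nabla F|,\qquad v'(s)\ge e^s\int_{\{F=s\}}\frac1{|\nabla F|}\ge\frac{v(s)}{1-\rho(s)} .
\]
By \eqref{vB}, the quotient $v/v_B$ is nondecreasing.

Let $r(s)=\int_0^s(1-\rho)^{-1/2}$ be the distance to the tip in the Bryant soliton, and let $p$ be a minimum point of $F$. By \eqref{grad}, $r(F)$ is $1$-Lipschitz. So $\{F<s\}$ contains the ball $B(p,r(s))$, and $\lim_{s\to0}v/v_B\ge1$. On the other hand, the formula for $v$ and Lemma \ref{asym} give $\lim_{s\to\infty}v/v_B=1/|\Gamma|$. Hence $\Gamma$ is trivial and $v=v_B$. It follows that equality holds in \eqref{grad} on almost every level set. The regular points of $F$ are dense, because $\Delta F>0$. Thus equality holds everywhere, that is, $R=\rho(F)$.

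Now \eqref{ode} forces equality in \eqref{CS}. So, at regular points,
\[
Hess\,F=Ric=\alpha_B(F)\,e_0\otimes e_0+\beta_B(F)\,\pi .
\]
The critical points of $F$ lie in $\{F=0\}$, and there $Hess\,F=g/n$ by continuity. As $M$ is connected and $F$ is proper, $p$ is the only critical point. Then $r(F)$ is the distance to $p$, and the geodesic spheres about $p$ are umbilic, with the same principal curvatures as in the Bryant soliton. Hence $g=dr^2+\varphi^2g_{\Sp^d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Suppose that (i) fails. By Proposition \ref{compare}, $f>0$ on $M$, so
\[
\hat g=\Phi(f)^{\frac4{n-2}}g
\]
is a smooth metric. We have $\Delta\Phi(f)=R\Phi'+(1-R)\Phi''$. By \eqref{Phi}, the scalar curvature $\hat R$ of $\hat g$ satisfies
\begin{equation}\label{key}
\Phi^{\frac{n+2}{n-2}}\hat R=R\Lambda-c_n(1-R)\Phi''=\frac{\Lambda(f)}{1-\rho(f)}\,\big(R-\rho(f)\big).
\end{equation}
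Lemma \ref{sign} and Proposition \ref{compare} give $\hat R\ge0$. At a minimum point of $f$ we have $R=1>\rho(f)$, so $\hat R>0$ there.

On the end, we use $\xi=\xi(s)$ as the radial coordinate. By \eqref{endmetric},
\[
\hat g=\frac{1-\rho(f)}{1-R}\,d\xi^2+\xi^2h_s .
\]
Since $\log\xi$ is comparable to $\sqrt s$, a quantity that decays exponentially in $s$ decays faster than every power of $\xi$. Also, $\xi\partial_\xi=\varphi\sqrt{1-\rho}\,\partial_s$. By Proposition \ref{profile}, the difference between $\hat g$ and the flat cone metric $d\xi^2+\xi^2h$ is therefore $O(\xi^{-N})$ for every $N$, together with all its derivatives. In particular, $\hat g$ is complete and ALE, and its ADM mass is zero.

The last step is the usual conformal deformation \cite{SY79,Sch}. Since $\hat R\ge0$ decays rapidly, there is a positive solution of
\[
c_n\hat\Delta w=\hat Rw,\qquad w=1+B\,\xi^{2-n}+O(\xi^{1-n}),
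\]
with the corresponding expansions for derivatives. Integration over $M$ gives
\[
-c_n(n-2)\,Vol(\Sp^d/\Gamma)\,B=\int_M\hat Rw\,d\hat V>0 .
\]
The metric $w^{4/(n-2)}\hat g$ is complete, scalar-flat and ALE. Its mass is a positive multiple of $B$, hence negative. This is (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The end of $M$ is simply connected. If $M$ were not orientable, its orientation cover would be a connected steady soliton with $R>0$ and two ends, contrary to Proposition \ref{ends}. So Proposition \ref{pmt} applies, and it excludes case (ii) of Theorem \ref{thmB}.
\end{proof}

\section{Proof of Theorems \ref{thmC} and \ref{thmD}}\label{four}

Recall that $\nu(g)$ is the infimum of
\[
\int_M\Big(\tau\big(4|\nabla w|^2+Rw^2\big)-w^2\log w^2\Big)dV-\frac n2\log(4\pi\tau)-n
\]
over all $\tau>0$ and all $w\in C_c^\infty(M)$ with $\int w^2dV=1$. A lower bound for $\nu$ is scale invariant, passes to pointed smooth limits, and implies noncollapsing \cite{Per}. A flat cone $\RR^4/G$ has $\nu\le-\log|G|$. Note that $2/e>1/2$. We also recall that $R\ge0$ on complete steady and shrinking solitons \cite{Chen}.

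The first lemma is a variant of the point selection argument in \cite{CFSZ}.

\begin{lemma}\label{cpt}
Fix $\nu_0>-\log2$.
\begin{enumerate}
\item A complete Ricci-flat four-manifold with $\nu\ge\nu_0$ is $\RR^4$.
\item Let $(M_i^4,g_i,x_i)$ be complete, with $\nu(g_i)\ge\nu_0$ and $Ric+Hess\,F_i=\lambda_ig_i$, where $0\le\lambda_i\le\frac12$. Suppose that, for each $r$, the functions $R$ and $|\nabla F_i|$ are bounded on $B(x_i,r)$ independently of $i$. Then so is $|Rm|$, and a subsequence converges smoothly to a complete gradient soliton with $\nu\ge\nu_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), noncollapsing gives Euclidean volume growth. By Cheeger and Naber \cite{CN}, the manifold is then ALE, asymptotic to some $\RR^4/G$. The entropy bound forces $G$ to be trivial, and Bishop's theorem shows that the manifold is $\RR^4$.

In (2), suppose that $|Rm|$ is unbounded on balls of some fixed radius. Point selection gives points at which $|Rm|\to\infty$ and around which the metrics, rescaled to have $|Rm|=1$ at the center, have bounded curvature on larger and larger balls. After this rescaling, $\lambda_i$, $R$ and $|\nabla F_i|$ tend to zero. Shi's estimates and noncollapsing give a complete, nonflat, Ricci-flat limit with $\nu\ge\nu_0$. This contradicts (1). So $|Rm|$ is locally uniformly bounded, and the same two tools give the convergence.
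\end{proof}

We also need Bamler's description of tangent flows at infinity \cite{Bam20}, in the version for complete flows with bounded curvature \cite[Appendix]{Bam21}.

\begin{proposition}\label{bamler}
Let $(M^4,g(t))_{t\le0}$ be a complete nonflat Ricci flow with bounded curvature and $\nu(g(t))\ge\nu_0>-\log2$. Let $\mathsf m_t$ be the conjugate heat kernel measures based at a point $(x_0,0)$. Then every sequence $\tau_i\to\infty$ has a subsequence along which
\[
\big(M,\ \tau_i^{-1}g(\tau_it),\ \mathsf m_{\tau_it}\big)
\]
converges smoothly, on compact subsets of $Y\times(-\infty,0)$, to the self-similar flow of a complete nonflat shrinking soliton $Y$ with its normalized weighted measures.
\end{proposition}

In general, Bamler's limit is an orbifold with isolated singularities, and the convergence is smooth away from them. Here the entropy bound excludes singular points.

\begin{proof}[Proof of Theorem \ref{thmC}]
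If $M$ is Ricci-flat, we apply Lemma \ref{cpt}(1). Otherwise $R>0$ by the strong maximum principle, and we normalize by \eqref{norm}. Lemma \ref{cpt}(2), applied to arbitrary sequences of base points, shows that the curvature is bounded. By Theorem \ref{thmA}, it suffices to prove that $M$ is asymptotically cylindrical with trivial group. For singularity models this step is carried out in \cite{BCDMZ}, and we follow the same idea.

Let $\phi_t$ be the flow of $-X$. Then $g(t)=\phi_t^*g$ is a Ricci flow, to which Proposition \ref{bamler} applies. On the regions that converge to $Y$, the curvature of $g(-\tau_i)$ is $O(\tau_i^{-1})$. So $|X|\to1$ there. In the rescaled metrics, the functions $\tau_i^{-1/2}f\circ\phi_{-\tau_i}$ have gradients of length tending to one and Hessians of size $O(\tau_i^{-1/2})$. Hence $Y=Y'\times\RR$, where $Y'$ is a nonflat three-dimensional shrinking soliton with density larger than $2/e$. By the three-dimensional classification \cite{CCZ}, $Y'$ is a finite quotient of $\Sp^3$ or of $\Sp^2\times\RR$. The density of $\Sp^2\times\RR$ is $2/e$, and nontrivial quotients have density at most $1/2$. Thus $Y=\Sp^3\times\RR$, for every sequence $\tau_i$.

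Call $x\in M$ an \emph{$\eta$-point} if $R(x)\le\eta$ and $(M,R(x)g,x)$ is $\eta$-close to the round cylinder. By the previous paragraph, there are numbers $\eta_j\to0$ and compact connected sets $N_j\subset M$, defined for all large $j$, such that
\[
\mathsf m_t(N_j)>\tfrac12\quad\text{and}\quad\phi_t(N_j)\text{ consists of $\eta_j$-points}\qquad\text{for }t\in[-2^{j+1},-2^j].
\]
Let $T_j$ be the union of these sets $\phi_t(N_j)$. It is compact and connected. The sets $N_j$ and $N_{j+1}$ intersect, since both have measure greater than $\frac12$ at time $-2^{j+1}$. Hence $T_j$ meets $T_{j+1}$. Since $R>0$, the sets $T_j$ leave every compact set.

As in the proof of Lemma \ref{asym}, the component of the level set of $f$ through an $\eta_j$-point is a regular three-sphere. It consists of $\eta_j'$-points, where $\eta_j'\to0$. Let $T_j'$ be the union of these spheres through the points of $T_j$. For $j_0$ large, $\bigcup_{j\ge j_0}T_j'$ is closed, connected and noncompact, and it is fibered by regular level spheres. So it contains a properly embedded tube $\Sp^3\times[0,\infty)$. By Proposition \ref{ends}, the complement of this tube is bounded. Each $T_j'$ is compact, so the points of any divergent sequence eventually lie in sets $T_j'$ with $j\to\infty$. Thus $M$ is asymptotically cylindrical with trivial group.
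\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Suppose that no such $A$ exists. Then there are shrinking solitons $(M_i,g_i,f_i)$ with $\Theta\ge\theta$, and points $x_i$ at which (ii) fails and
\begin{equation}\label{bad}
|Rm|(x_i)>i+\varepsilon f_i(x_i).
\end{equation}
By Li and Wang \cite{LW}, $\nu(g_i)\ge\log\theta$. Put $L_i=1+f_i(x_i)$. In the metric $L_ig_i$, the soliton constant is $1/(2L_i)$ and
\[
R+|\nabla f_i|^2=f_i/L_i .
\]
Since $\sqrt{f_i}$ is $\frac12$-Lipschitz for $g_i$, the right side is uniformly bounded on every ball of fixed radius about $x_i$. By Lemma \ref{cpt}(2), $|Rm|_{g_i}(x_i)\le CL_i$. Together with \eqref{bad}, this gives $L_i\to\infty$.

Consequently, a subsequence of $(M_i,L_ig_i,x_i)$, with the potentials $f_i(x_i)-f_i$, converges to a complete steady soliton satisfying \eqref{steady}, \eqref{norm} and $\nu\ge\log\theta$. By \eqref{bad}, the limit has $|Rm|\ge\varepsilon$ at the base point. By Theorem \ref{thmC}, it is the Bryant soliton. As $L_i/f_i(x_i)\to1$, alternative (ii) holds at $x_i$ for large $i$. This is a contradiction.
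\end{proof}

\begin{thebibliography}{99}

\bibitem{App} A. Appleton, \emph{A family of non-collapsed steady Ricci solitons in even dimensions greater or equal to four}, arXiv:1708.00161.

\bibitem{BQ} D. Bakry and Z. Qian, \emph{Some new results on eigenvectors via dimension, diameter, and Ricci curvature}, Adv. Math. 155 (2000).

\bibitem{Bam20} R. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

\bibitem{Bam21} R. Bamler, \emph{On the fundamental group of non-collapsed ancient Ricci flows}, arXiv:2110.02254.

\bibitem{BCDMZ} R. Bamler, B. Chow, Y. Deng, Z. Ma and Y. Zhang, \emph{Four-dimensional steady gradient Ricci solitons with $3$-cylindrical tangent flows at infinity}, Adv. Math. 401 (2022).

\bibitem{BS} R. Beig and W. Simon, \emph{On the uniqueness of static perfect-fluid solutions in general relativity}, Comm. Math. Phys. 144 (1992).

\bibitem{BW} C. B\"ohm and B. Wilking, \emph{Manifolds with positive curvature operators are space forms}, Ann. of Math. 167 (2008).

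\bibitem{Br11} S. Brendle, \emph{Uniqueness of gradient Ricci solitons}, Math. Res. Lett. 18 (2011).

\bibitem{Br13} S. Brendle, \emph{Rotational symmetry of self-similar solutions to the Ricci flow}, Invent. Math. 194 (2013).

\bibitem{Br14} S. Brendle, \emph{Rotational symmetry of Ricci solitons in higher dimensions}, J. Differential Geom. 97 (2014).

\bibitem{Bry} R. Bryant, \emph{Ricci flow solitons in dimension three with $SO(3)$-symmetries}, preprint, 2005.

\bibitem{CCZ} H.-D. Cao, B.-L. Chen and X.-P. Zhu, \emph{Recent developments on Hamilton's Ricci flow}, Surv. Differ. Geom. 12 (2008).

\bibitem{CC} H.-D. Cao and Q. Chen, \emph{On locally conformally flat gradient steady Ricci solitons}, Trans. Amer. Math. Soc. 364 (2012).

\bibitem{CHI} H.-D. Cao, R. Hamilton and T. Ilmanen, \emph{Gaussian densities and stability for some Ricci solitons}, arXiv:math/0404165.

\bibitem{CRZ} H.-D. Cao, E. Ribeiro Jr and D. Zhou, \emph{Four-dimensional complete gradient shrinking Ricci solitons}, J. Reine Angew. Math. 778 (2021).

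\bibitem{CX} H.-D. Cao and J. Xie, \emph{A note on the classification of four-dimensional gradient steady and expanding Ricci solitons}, arXiv:2603.27793.

\bibitem{CMZ} P.-Y. Chan, Z. Ma and Y. Zhang, \emph{Ancient Ricci flows with asymptotic solitons}, arXiv:2106.06904.

\bibitem{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension $4$ conjecture}, Ann. of Math. 182 (2015).

\bibitem{Chen} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).

\bibitem{CFSZ} B. Chow, M. Freedman, H. Shin and Y. Zhang, \emph{Curvature growth of some $4$-dimensional gradient Ricci soliton singularity models}, Adv. Math. 372 (2020).

\bibitem{Dahl} M. Dahl, \emph{The positive mass theorem for ALE manifolds}, Banach Center Publ. 41 (1997).

\bibitem{DZ} Y. Deng and X. Zhu, \emph{Higher dimensional steady Ricci solitons with linear curvature decay}, J. Eur. Math. Soc. 22 (2020).

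\bibitem{Fang} H. Fang, \emph{Symmetry and uniqueness of four-dimensional steady Ricci solitons}, arXiv:2612.01639.

\bibitem{Hui} G. Huisken, \emph{Ricci deformation of the metric on a Riemannian manifold}, J. Differential Geom. 21 (1985).

\bibitem{Kr} P. Kr\"oger, \emph{On the spectral gap for compact manifolds}, J. Differential Geom. 36 (1992).

\bibitem{Law} M. Law, \emph{On steady and expanding Ricci solitons with asymptotic symmetries}, arXiv:2505.20576.

\bibitem{LeB} C. LeBrun, \emph{Counter-examples to the generalized positive action conjecture}, Comm. Math. Phys. 118 (1988).

\bibitem{LW} Y. Li and B. Wang, \emph{Heat kernel on Ricci shrinkers}, Calc. Var. Partial Differential Equations 59 (2020).

\bibitem{LM} L. Lindblom and A. K. M. Masood-ul-Alam, \emph{On the spherical symmetry of static stellar models}, Comm. Math. Phys. 162 (1994).

\bibitem{Loh} J. Lohkamp, \emph{The higher dimensional positive mass theorem II}, arXiv:1612.07505.

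\bibitem{MW11} O. Munteanu and J. Wang, \emph{Smooth metric measure spaces with non-negative curvature}, Comm. Anal. Geom. 19 (2011).

\bibitem{MW15} O. Munteanu and J. Wang, \emph{Geometry of shrinking Ricci solitons}, Compos. Math. 151 (2015).

\bibitem{Per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Sch} R. Schoen, \emph{Variational theory for the total scalar curvature functional for Riemannian metrics and related topics}, Lecture Notes in Math. 1365, Springer, 1989.

\bibitem{SY79} R. Schoen and S.-T. Yau, \emph{On the proof of the positive mass conjecture in general relativity}, Comm. Math. Phys. 65 (1979).

\bibitem{SY22} R. Schoen and S.-T. Yau, \emph{Positive scalar curvature and minimal hypersurface singularities}, Surv. Differ. Geom. 24 (2022).

\bibitem{Wit} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. 80 (1981).

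\bibitem{ZZ} Z. Zhao and X. Zhu, \emph{Rigidity of the Bryant Ricci soliton}, arXiv:2212.02889.

\end{thebibliography}

\end{document}
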